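\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\de}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title[A maximum principle at infinity]{A Maximum Principle at Infinity for Anisotropic Minimal Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
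We prove a maximum principle at infinity for surfaces in $\R^3$ that are stationary for an arbitrary even elliptic integrand. If two connected properly immersed surfaces of this kind are a positive distance apart, then either this distance equals the distance from the boundary of one of them to the other, or they are parallel planes. The boundaries may be non-compact, and no bound on curvature, area or ellipticity ratio is assumed. In particular, the conclusion of the strong halfspace theorem of Hoffman--Meeks holds after a generic translation of one of the surfaces. We also prove the anisotropic version of Xavier's halfspace theorem for non-proper surfaces of bounded curvature. The proofs do not use stable surfaces, and they apply as well to supports of stationary varifolds and to non-variational equations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The maximum principle prevents two disjoint minimal surfaces in $\R^3$ from having a closest pair of interior points, unless they are flat. For non-compact surfaces there may be no closest pair, and one needs a version of the principle that holds at infinity. The first such results, for embedded ends, are due to Langevin--Rosenberg \cite{LR}. Hoffman--Meeks \cite{HM} proved the strong halfspace theorem: two disjoint, connected, properly immersed minimal surfaces without boundary are parallel planes. After further work in \cite{MR1,Soret}, Meeks--Rosenberg \cite{MR2} treated surfaces with arbitrary boundary. They showed that if $\Sigma_1,\Sigma_2$ are disjoint, connected and properly immersed, and one of them has boundary, then
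\begin{equation}\label{eq:MR}
\dist(\Sigma_1,\Sigma_2)=\min\{\dist(\de\Sigma_1,\Sigma_2),\,\dist(\Sigma_1,\de\Sigma_2)\}.
\end{equation}
For non-proper surfaces, Xavier \cite{X} proved that a complete minimal surface of bounded curvature in a halfspace is a plane. This was extended to pairs of surfaces by Rosenberg \cite{Ros} and Bessa--Jorge--Oliveira \cite{BJO}.

\medskip

This paper studies the same questions for critical points of an anisotropic energy
\[
\mathbf F(\Sigma)=\int_\Sigma F(\nu_\Sigma)\,d\mathcal H^2,
\]
where $F$ is an even elliptic integrand on $\R^3$. The case in which one of the two surfaces is a plane, and the other is proper and has no boundary, is understood: Bergner \cite{Bergner} proved the corresponding halfspace theorem, and Yang \cite{Yang} gave a direct proof with a logarithmic barrier. We do not know of a result that compares two general $F$-minimal surfaces for every $F$.

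The difficulty lies in the classical method. One solves a Plateau problem between $\Sigma_1$ and $\Sigma_2$ to obtain a stable surface. One then uses that complete stable minimal surfaces are planes \cite{dCP,FCS,Pog}, or the associated curvature estimate \cite{Schoen}. In the anisotropic setting, these two facts are available only under a pinching condition on $F$ or an area bound; see for instance \cite{Lin,W1,CL}. The surface trapped between $\Sigma_1$ and $\Sigma_2$ need not satisfy a quadratic area bound, and there is no monotonicity formula to fall back on \cite{Allard}.

\medskip

We avoid stable surfaces and compare $\Sigma_1$ with $\Sigma_2$ directly. We state the results informally here and refer to Section~\ref{sec:main} for the precise formulations.

\begin{thm*}[Theorems \ref{thm:sets} and \ref{thm:surfaces}]
Let $F$ be any even elliptic integrand on $\R^3$, and let $\Sigma_1,\Sigma_2$ be connected, properly immersed $F$-minimal surfaces with $\dist(\Sigma_1,\Sigma_2)>0$. If one of them has boundary, then \eqref{eq:MR} holds. If neither has boundary, they are parallel planes.
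\end{thm*}

The proof uses only that the surfaces satisfy the comparison principle for an elliptic equation whose coefficients depend on the normal. It therefore applies to equations with no variational structure. It also applies to closed sets that are minimal in the viscosity sense of White \cite{W2} and De Philippis--De Rosa--Hirsch \cite{DDH}, such as supports of stationary varifolds, about whose regularity nothing is assumed.

The same barrier handles non-proper surfaces.

\begin{thm*}[Theorem \ref{thm:xavier} and Corollary \ref{cor:generic}]
A complete connected $F$-minimal surface of bounded curvature contained in a halfspace is a plane. Moreover, let $\Sigma_1,\Sigma_2$ be complete connected $F$-minimal surfaces without boundary, each of them proper or of bounded curvature. Unless they are parallel planes, $\Sigma_1$ meets $\Sigma_2+v$ for all $v$ in an open dense subset of $\R^3$.
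\end{thm*}

These results fall short of the full theorems of Hoffman--Meeks and Meeks--Rosenberg in one respect: those theorems also cover disjoint surfaces at distance zero. We treat that case only when one of the surfaces is a Lipschitz graph (Theorem~\ref{thm:graph}). For a general integrand and two general surfaces it remains open.

\subsection{Organization and sketch of proofs}

In Section~\ref{sec:prelim} we fix the setting and state the results.

In Section~\ref{sec:barrier} we construct the barrier. It is defined on a multi-sheeted domain over the plane, whose area growth may be arbitrary. If $D$ is the distance to the boundary of the domain, then $\log D$ is superharmonic, as in the classical theory of Riemann domains. The function $\log\log D$ is still unbounded, and it is strictly superharmonic by a margin that absorbs the errors caused by the nonlinearity.

In Section~\ref{sec:mp} we prove the maximum principle at infinity, in three steps.
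\begin{enumerate}
\item We consider pairs $(x,y)\in\Sigma_1\times\Sigma_2$ whose displacement $x-y$ is close to one fixed, almost minimal, displacement. Near the midpoints of these pairs, the set of points equidistant from the two surfaces is a multi-sheeted Lipschitz graph over a fixed plane. This is similar to Ilmanen's interposition of a hypersurface between two closed sets \cite{Ilm}.
\item We minimize a smooth function of $x-y$ plus a small multiple of the barrier, and apply the theorem on sums \cite{CIL}. The equation depends on the normal, so the norm used to measure $D$ must depend on the normal as well. We achieve this by letting it depend on $x-y$.
\item We deduce that a sheet of the equidistant set is an entire graph, over which the displacement is constant. This produces a plane in each surface.
\end{enumerate}
As in \cite{MR2}, the underlying fact is that the region of almost contact is parabolic. There it is derived from stability, and here from the barrier.

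In Section~\ref{sec:halfspace} we prove the halfspace theorems. Appendix~\ref{sec:aux} contains two standard lemmas.

\section{Preliminaries and main results}\label{sec:prelim}

\subsection{Setup}

We fix a map $a$ from $\R^3\setminus\{0\}$ to the symmetric $3\times3$ matrices, with the following properties.
\begin{enumerate}
\item[(H1)] \emph{Regularity and evenness.} The map $a$ is of class $C^2$, and $a(tp)=a(p)$ for all $t\neq0$.
\item[(H2)] \emph{Ellipticity.} We have $a(p)p=0$, and there is $\lambda>0$ such that
\[
\lambda|w|^2\le\langle a(p)w,w\rangle\le\lambda^{-1}|w|^2\qquad\text{for all }w\perp p.
\]
\end{enumerate}
An immersed $C^2$ surface with unit normal $\nu$ and second fundamental form $A$ is \emph{$a$-minimal} if $\tr(a(\nu)A)=0$. This condition does not depend on the sign of $\nu$. It is invariant under translations and dilations, and an orthogonal change of coordinates replaces $a$ by another map satisfying (H1) and (H2).

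An \emph{even elliptic integrand} is a positive, even, one-homogeneous function $F\in C^4(\R^3\setminus\{0\})$ such that $D^2F(p)$ is positive definite on $p^\perp$. The map $a(p)=|p|D^2F(p)$ then satisfies (H1) and (H2), and the $a$-minimal surfaces are exactly the $F$-minimal ones.

\begin{definition}\label{def:set}
Let $B\subset Z\subset\R^3$ be closed sets. We say that $Z$ is \emph{$a$-minimal off $B$} if the following holds. Whenever $\varphi$ is $C^2$ near a point $x\in Z\setminus B$, $D\varphi(x)\ne0$, and $\varphi|_Z$ has a local minimum at $x$, we have
\begin{equation}\label{eq:visc}
\tr\big(a(D\varphi(x))\,D^2\varphi(x)\big)\ge0.
\end{equation}
\end{definition}

By Lemma~\ref{lem:examples}, this class contains the images of properly immersed $a$-minimal surfaces with boundary, the closures of complete $a$-minimal surfaces of bounded curvature, and the supports of $F$-stationary varifolds.

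\subsection{Notation}
\begin{itemize}
\item We write $e=(0,0,1)$ and $x=(x',x_3)$, and we set $\pi(x)=x'$.
\item $a'(q)$ is the upper left $2\times2$ block of $a(q)$. By (H2), it is uniformly positive definite for $|q-e|\le\frac1{10}$. For such $q$ and for $w\in\R^2$ we set
\[
N_q(w)=\langle a'(q)^{-1}w,w\rangle^{1/2}.
\]
These norms are uniformly comparable to $|w|$.
\item $\sigma(p)$ is the non-negative square root of $a(p)$. If $|p|=1$, then $\sigma(p)=(a(p)+p\otimes p)^{1/2}-p\otimes p$. Hence $\sigma$ is even and locally Lipschitz.
\item The distance to the empty set is $+\infty$. Given closed sets $B_i\subset Z_i$, $i=1,2$, we put
\[
\delta=\dist(Z_1,Z_2),\qquad \delta_\de=\min\{\dist(B_1,Z_2),\,\dist(Z_1,B_2)\}.
\]
Note that $\delta\le\delta_\de$.
\end{itemize}

\subsection{Main results}\label{sec:main}

Our main theorem concerns closed sets.

\begin{thm}\label{thm:sets}
For $i=1,2$, let $Z_i$ be a non-empty closed set which is $a$-minimal off $B_i$. Assume that $0<\delta<\delta_\de$. Then for every $\delta'>\delta$ there are parallel planes $P_i\subset Z_i\setminus B_i$ with $\dist(P_1,P_2)<\delta'$.
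\end{thm}

For connected surfaces it takes the following form.

\begin{thm}\label{thm:surfaces}
Let $\Sigma_1,\Sigma_2$ be connected, properly immersed $a$-minimal surfaces with possibly empty boundary, and assume that $\dist(\Sigma_1,\Sigma_2)>0$. If $\de\Sigma_1\cup\de\Sigma_2\neq\emptyset$, then \eqref{eq:MR} holds. Otherwise $\Sigma_1$ and $\Sigma_2$ are parallel planes.
\end{thm}

The next two results do not require properness.

\begin{thm}\label{thm:xavier}
A complete, connected, immersed $a$-minimal surface without boundary, which has bounded second fundamental form and lies in a halfspace, is a plane.
\end{thm}

\begin{corollary}\label{cor:generic}
Let $\Sigma_1,\Sigma_2$ be complete, connected, immersed $a$-minimal surfaces without boundary. Assume that each of them is proper or has bounded second fundamental form, and that they are not parallel planes. Then $\dist(\Sigma_1,\Sigma_2)=0$. Moreover, for all $v$ in an open dense subset of $\R^3$, the surfaces $\Sigma_1$ and $\Sigma_2+v$ have a point of transverse intersection.
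\end{corollary}

Finally, when one of the sets is a Lipschitz graph, disjointness can replace the assumption $\delta>0$.

\begin{thm}\label{thm:graph}
Let $K\subset\R^2$ be closed and non-empty, and let $f:K\to\R$ be Lipschitz, with $a$-minimal graph over the interior of $K$. Let $Z_2$ be the graph of $f$ and $B_2$ the graph of $f|_{\de K}$. Let $Z_1$ be non-empty, $a$-minimal off $B_1$, and disjoint from $Z_2$. Then $\delta=\delta_\de$, unless $Z_2$ is a plane.
\end{thm}

\begin{rmk}
These statements are specific to surfaces. For $n\ge3$, the catenoid in $\R^{n+1}$ lies in a slab, and so it is a positive distance from a hyperplane.
\end{rmk}

\section{A barrier on multi-sheeted domains}\label{sec:barrier}

\subsection{The inner radius}

A \emph{Riemann domain} is a Hausdorff space $\Omega$ with a local homeomorphism $\pi:\Omega\to\R^2$. A \emph{section} over an open set $U\subset\R^2$ is a continuous map $s:U\to\Omega$ with $\pi\circ s=\mathrm{id}$. The image of a section is open. Two sections over a connected set coincide if they agree at one point. A section over $\R^2$ is called \emph{entire}.

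For $\xi\in\Omega$ and $|q-e|\le\frac1{10}$, let $D(\xi,q)$ be the supremum of the radii $R$ for which there is a section through $\xi$ over the ellipse $\{w:N_q(w-\pi(\xi))<R\}$.

\begin{lemma}\label{lem:radius}
Assume that $\Omega$ has no entire section. Then $D$ is positive, finite and continuous. For every $(\xi,q)$ there is a point $p\in\R^2$ with $D(\xi,q)=N_q(\pi(\xi)-p)$ and with the following properties.
\begin{enumerate}
\item The section through $\xi$ over the ellipse of radius $D(\xi,q)$ does not extend to a neighborhood of $p$.
\item For all $(\tilde\xi,\tilde q)$ near $(\xi,q)$ we have $D(\tilde\xi,\tilde q)\le N_{\tilde q}(\pi(\tilde\xi)-p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By uniqueness, the sections through $\xi$ over increasing ellipses extend one another. Hence $D(\xi,q)$ is finite, and there is a section $s$ through $\xi$ over the open ellipse $E$ of radius $D(\xi,q)$.

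Suppose that every $p\in\de E$ is the center of a disc $U_p$ which carries a section equal to $s$ on $U_p\cap E$. If two of these discs intersect, their intersection contains a point of the segment joining the centers. Being open, it then meets $E$, so the two sections agree on it. Therefore $s$ extends to a neighborhood of $\overline E$, which contradicts the definition of $D$. This gives a point $p\in\de E$ satisfying (1).

Every $\tilde\xi$ near $\xi$ lies in $s(E)$. If (2) failed, there would be a section $\tilde s$ through $\tilde\xi$ over an open ellipse $\tilde E$ containing $p$. It would agree with $s$ at $\pi(\tilde\xi)$, and so on the convex set $E\cap\tilde E$. This contradicts (1).

Property (2) shows that $D$ is upper semicontinuous. If $R<D(\xi,q)$ and $(\tilde\xi,\tilde q)$ is near $(\xi,q)$, then the $N_{\tilde q}$-ellipse of radius $R$ about $\pi(\tilde\xi)$ lies in $E$. Hence $D$ is also lower semicontinuous.
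\end{proof}

\subsection{The double logarithm}

Given $p\in\R^2$, $0<r\le1$ and $0<\eta\le1$, we define functions of $(x,q)$ by
\begin{equation}\label{eq:b}
R=N_q(x'-p),\qquad \ell=1+\log\frac Rr,\qquad b=\eta\log\ell .
\end{equation}
They are of class $C^2$ near any point where $R\ge r$, and $\ell\ge1$ at such a point.

\begin{lemma}\label{lem:barrier}
There is a constant $C$, depending only on $a$, such that wherever $R\ge r$,
\begin{equation}\label{eq:bder}
|D_qb|+|D^2_{qq}b|\le\frac{C\eta}{\ell},\qquad |D_xb|+|D^2_{xq}b|\le\frac{C\eta}{\ell R},
\end{equation}
and, for every symmetric matrix $M$,
\begin{equation}\label{eq:bstrict}
\tr(M\,D^2_{xx}b)\le-\frac{\eta}{\ell^2R^2}\big(1-C\ell\,|M-a(q)|\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\beta=\log R$. By homogeneity in $x'-p$, a derivative of $\beta$ of total order one or two which involves $j$ differentiations in $x$ is bounded by $CR^{-j}$. Since
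\[
Db=\frac\eta\ell D\beta,\qquad D^2b=\frac\eta\ell D^2\beta-\frac\eta{\ell^2}D\beta\otimes D\beta,
\]
we obtain \eqref{eq:bder}, together with $|D^2_{xx}b|\le C\eta/(\ell R^2)$.

Put $Q=a'(q)^{-1}$ and $w=x'-p$. The function $\beta$ does not depend on $x_3$, and
\[
D_{x'}\beta=\frac{Qw}{R^2},\qquad D^2_{x'x'}\beta=\frac Q{R^2}-2\,\frac{Qw\otimes Qw}{R^4}.
\]
Hence $\tr(a(q)D^2_{xx}\beta)=0$ and $\langle a(q)D_x\beta,D_x\beta\rangle=R^{-2}$. It follows that $\tr(a(q)D^2_{xx}b)=-\eta/(\ell^2R^2)$. Combined with the bound on $|D^2_{xx}b|$, this gives \eqref{eq:bstrict}.
\end{proof}

\section{The maximum principle at infinity}\label{sec:mp}

In this section $Z_1,Z_2$ are as in Theorem~\ref{thm:sets}.

\subsection{The two-point inequality}

\begin{lemma}\label{lem:twopoint}
Let $\varphi$ be $C^2$ near a point $(x,y)\in(Z_1\setminus B_1)\times(Z_2\setminus B_2)$, and suppose that $\varphi|_{Z_1\times Z_2}$ has a local minimum there. Assume that $p_+=D_x\varphi$ and $p_-=-D_y\varphi$ are non-zero at $(x,y)$. Then
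\[
\sum_{k=1}^3D^2\varphi(x,y)[V_k,V_k]\ge0,\qquad V_k=\big(\sigma(p_+)e_k,\ \sigma(p_-)e_k\big)\in\R^6,
\]
where $e_1,e_2,e_3$ is the standard basis.
\end{lemma}

\begin{proof}
Call $(p,X)$ a \emph{jet} of a closed set $Z$ at $x\in Z$ if
\[
\langle p,\tilde x-x\rangle+\tfrac12\langle X(\tilde x-x),\tilde x-x\rangle\ge-o(|\tilde x-x|^2)\qquad\text{as }Z\ni\tilde x\to x.
\]
We use the theorem on sums \cite[Theorem 3.2]{CIL}, applied to the zero functions on the locally compact sets $Z_1,Z_2$. With $H=D^2\varphi(x,y)$, it states that for every $\tau>0$ there are symmetric matrices $X,Y$ such that
\[
\begin{pmatrix}X&0\\0&Y\end{pmatrix}\le H+\tau H^2,
\]
and such that $(D_x\varphi,X)$ and $(D_y\varphi,Y)$ are limits of jets of $Z_1$ and $Z_2$, at points converging to $x$ and $y$ respectively.

Let $(\tilde p,\tilde X)$ be a jet of $Z_i$ at a point outside $B_i$, with $\tilde p\ne0$. Testing \eqref{eq:visc} with quadratic polynomials whose Hessian is slightly larger than $\tilde X$, we get $\tr(a(\tilde p)\tilde X)\ge0$. This inequality passes to the limit. Since $a$ is even,
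\[
0\le\tr(a(p_+)X)+\tr(a(p_-)Y)\le\sum_k(H+\tau H^2)[V_k,V_k].
\]
Now let $\tau\to0$.
\end{proof}

\subsection{The equidistant surface}

After a dilation we may assume that $\delta=1$. Take pairs $(x_k,y_k)\in Z_1\times Z_2$ with $|x_k-y_k|\to1$. After passing to a subsequence and rotating, we have $x_k-y_k\to e$. We set
\[
r_0=\tfrac1{100},\qquad\text{and we fix }0<\eps\le\tfrac1{200}\text{ with }1+\eps<\delta_\de .
\]
For a pair $(x,y)$ we always write $m=\frac12(x+y)$ and $z=x-y$. Consider the closed set
\[
\cP=\{(x,y)\in Z_1\times Z_2:\ |z-e|\le\eps\}.
\]
Every pair in $\cP$ satisfies $x\notin B_1$ and $y\notin B_2$, because $|z|<\delta_\de$. Finally, let $\rho_i=\dist(\cdot,Z_i)$ and $u=\rho_2-\rho_1$.

\begin{lemma}\label{lem:mid}
Let $(x,y)\in\cP$. In the cylinder $\{|\xi'-m'|<r_0,\ |\xi_3-m_3|<3r_0\}$, the set $\{u=0\}$ is the graph of a $2$-Lipschitz function $f$ defined on the whole disc $\{|\xi'-m'|<r_0\}$. Moreover $|f(m')-m_3|\le|z-e|$.
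\end{lemma}

\begin{proof}
Let $|\xi-m|<\frac1{25}$, and let $\tilde x\in Z_1$ be a nearest point to $\xi$. With $\tau=\frac1{20}$ we have
\[
|\tilde x-\xi|\le|x-\xi|\le\tfrac12+\tau,\qquad |\xi-y-\tfrac12e|\le\tau .
\]
Since $|\tilde x-y|\ge1$, it follows that $|\tilde x-\xi+\frac12e|\ge1-\tau$. Squaring, we find
\[
\langle\tilde x-\xi,e\rangle\ge(1-\tau)^2-(\tfrac12+\tau)^2-\tfrac14=\tfrac12-3\tau\ge\tfrac12|\tilde x-\xi|.
\]
Thus $\de_3\rho_1\le-\frac12$ almost everywhere in the ball of radius $\frac1{25}$ about $m$. In the same way $\de_3\rho_2\ge\frac12$. So in this ball, which contains the cylinder, $u$ increases at rate at least $1$ along vertical segments.

From $\rho_i(m)\le\frac12|z|$ and $\rho_1+\rho_2\ge1$ we get $|u(m)|\le|z|-1\le|z-e|$. Since $u$ is $2$-Lipschitz, we have $|u(\xi',m_3)|\le2r_0+\eps<3r_0$ on the disc. Hence each vertical segment of the cylinder contains exactly one zero of $u$, and the bounds on $f$ follow.
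\end{proof}

Let $\cS$ be the union of these graphs over all pairs in $\cP$. Each graph is relatively open in $\{u=0\}$, so $(\cS,\pi)$ is a Riemann domain. We associate to a pair in $\cP$ the point
\[
\xi(x,y)=(m',f(m'))\in\cS .
\]
By Lemma~\ref{lem:mid}, this point depends continuously on the pair, and through it there is a section over the disc of radius $r_0$ about $m'$. For a connected component $\Gamma$ of $\cS$, the set
\[
\cP_\Gamma=\{(x,y)\in\cP:\ \xi(x,y)\in\Gamma\}
\]
is therefore open and closed in $\cP$.

\subsection{The key proposition}

We call a smooth function $h$ on the ball $\{|z-e|\le\eps\}$ \emph{admissible} if $|Dh-e|\le\frac1{20}$ on this ball and $h(z)\ge|z-e|^2$ for every pair in $\cP$.

\begin{proposition}\label{prop:key}
Let $\Gamma$ be a component of $\cS$, and let $\Omega\subset\Gamma$ be an open set with no entire section. Let $h$ be admissible, $0<t<\eps^2$ and $0<r\le1$. Assume that every pair in $\cP_\Gamma$ with $h(z)\le t$ satisfies
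\[
\xi(x,y)\in\Omega\qquad\text{and}\qquad D\big(\xi(x,y),Dh(z)\big)\ge r,
\]
where $D(\cdot,\cdot)$ is the inner radius of $\Omega$. Then $h\ge t$ on $\cP_\Gamma$.
\end{proposition}

\begin{proof}
Suppose that $h<t$ at some pair in $\cP_\Gamma$. Below, $C$ denotes constants which depend only on $a$ and $h$.

\medskip\noindent\textbf{Step 1: a minimum point.}
On the closed set $\mathcal K=\cP_\Gamma\cap\{h\le t\}$ define
\[
\Phi=h(z)+\eta\log\Big(1+\log\frac{D(\xi(x,y),Dh(z))}r\Big).
\]
By Lemma~\ref{lem:radius}, $\Phi$ is finite and continuous, and $\Phi\ge h\ge0$. For all small $\eta>0$ we have $I=\inf_{\mathcal K}\Phi<t$. We fix such an $\eta$, with $\eta/r$ smaller than a constant to be determined in terms of $a$ and $h$.

Let $0<\theta<t-I$, and choose a pair in $\mathcal K$, with midpoint $m_\theta$, at which $\Phi<I+\theta$. The function $\Phi+\theta|m-m_\theta|^2$ is coercive on $\mathcal K$, so it attains its minimum at some pair $(\hat x,\hat y)$. At this pair,
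\[
|\hat m-m_\theta|\le1,\qquad h(\hat z)\le\Phi<t<\eps^2 .
\]
In particular $|\hat z-e|<\eps$. Hence $\mathcal K$ contains a neighborhood of $(\hat x,\hat y)$ in $Z_1\times Z_2$.

Let $p$ be the point given by Lemma~\ref{lem:radius} for $(\xi(\hat x,\hat y),Dh(\hat z))$, and let $b$ be as in \eqref{eq:b}. By part (2) of that lemma, the $C^2$ function
\[
\varphi=h(z)+b(m,Dh(z))+\theta|m-m_\theta|^2
\]
lies above $\Phi+\theta|m-m_\theta|^2$ on $Z_1\times Z_2$ near $(\hat x,\hat y)$, with equality at that pair. So $\varphi|_{Z_1\times Z_2}$ has a local minimum at $(\hat x,\hat y)$. All quantities are evaluated at this pair from now on. We have $R\ge r$, and $\eta\log\ell\le\Phi<t$. Thus
\begin{equation}\label{eq:bounded}
\ell\text{ and }R\text{ are bounded above independently of }\theta.
\end{equation}

\medskip\noindent\textbf{Step 2: the second order inequality.}
In the variables $(m,z)$, the vectors in Lemma~\ref{lem:twopoint} are $p_\pm=D_z\varphi\pm\frac12D_m\varphi$. Put $q=Dh(\hat z)$. By \eqref{eq:bder} and $R\ge r$,
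\[
|p_\pm-q|\le C\Big(\frac\eta{r\ell}+\theta\Big),\qquad |p_+-p_-|\le C\Big(\frac\eta{\ell R}+\theta\Big).
\]
If $\eta/r$ and $\theta$ are small, then $|p_\pm-e|\le\frac1{10}$. The symmetric matrices
\[
S=\tfrac12\big(\sigma(p_+)+\sigma(p_-)\big),\qquad T=\sigma(p_+)-\sigma(p_-)
\]
therefore satisfy
\begin{equation}\label{eq:ST}
|S^2-a(q)|\le C\Big(\frac\eta{r\ell}+\theta\Big),\qquad |T|\le C\Big(\frac\eta{\ell R}+\theta\Big).
\end{equation}
The vector $V_k$ of Lemma~\ref{lem:twopoint} has $m$-component $Se_k$ and $z$-component $Te_k$. That lemma gives
\[
0\le\tr(S^2D^2_{mm}\varphi)+C\,|D^2_{mz}\varphi|\,|T|+C\,|D^2_{zz}\varphi|\,|T|^2 .
\]
By \eqref{eq:bstrict} and \eqref{eq:ST}, the first term is at most
\[
-\frac\eta{\ell^2R^2}\Big(1-\frac{C\eta}r-C\theta\ell\Big)+C\theta .
\]
By \eqref{eq:bder} we have $|D^2_{mz}\varphi|\le C\eta/(\ell R)$ and $|D^2_{zz}\varphi|\le C$. So the other two terms add up to at most $C\eta^2/(\ell^2R^2)+C\theta^2$. Since $r\le1$, we conclude that
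\begin{equation}\label{eq:final}
\frac\eta{\ell^2R^2}\Big(1-\frac{C\eta}r-C\theta\ell\Big)\le C\theta .
\end{equation}
We take $\eta$ so small that $C\eta/r\le\frac12$, and then let $\theta\to0$. By \eqref{eq:bounded}, the left side of \eqref{eq:final} stays above a positive constant, while the right side tends to zero. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sets}: producing the planes}

\begin{proof}[Proof of Theorem \ref{thm:sets}]
Recall that $\delta=1$. Let
\[
h_0(z)=|z|-1+|z-e|^2,\qquad t_0=\min\{\eps^2/100,\ \delta'-1\}.
\]
We have $|Dh_0-e|\le4\eps$ on the ball $\{|z-e|\le\eps\}$, and $|z|\ge1$ for every pair. So $h_0$ is admissible. Since $x_k-y_k\to e$, there is a component $\Gamma$ of $\cS$ such that
\[
\mu=\inf_{\cP_\Gamma}h_0<t_0 .
\]

\medskip\noindent\textbf{Step 1: $\Gamma$ is an entire graph.}
Through every point $\xi(x,y)\in\Gamma$ there is a section over a disc of radius $r_0$, and its image lies in $\Gamma$. If $\Gamma$ had no entire section, Proposition~\ref{prop:key} would apply with $\Omega=\Gamma$, $h=h_0$, $t=t_0$ and $r$ a small multiple of $r_0$. It would give $\mu\ge t_0$. Hence there is an entire section $s:\R^2\to\Gamma$. Its image is open and closed in $\Gamma$, so it equals $\Gamma$. By Lemma~\ref{lem:mid}, $\Gamma$ is the graph of a $2$-Lipschitz function on $\R^2$.

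\medskip\noindent\textbf{Step 2: one displacement occurs over every point.}
Take a sequence of pairs in $\cP_\Gamma$ along which $h_0\to\mu$ and $z\to z_0$. Then
\[
h_0(z_0)=\mu,\qquad |z_0-e|\le\sqrt\mu\le\eps/10,\qquad |z_0|\le1+\mu<\delta'.
\]
The function $h_1=h_0+|z-z_0|^2$ is admissible, and $\inf_{\cP_\Gamma}h_1=\mu$.

Fix $w\in\R^2$. We claim that for all $t\in(\mu,t_0)$ and $r'\in(0,1)$ there is a pair in $\cP_\Gamma$ with $h_1(z)\le t$ and $|m'-w|<r'$. If not, take $\Omega=\Gamma\setminus\{s(w)\}$. This set has no entire section, and its inner radius is $D(\xi,q)=N_q(\xi'-w)$. Proposition~\ref{prop:key} then applies with $r$ a small multiple of $r'$. It gives $h_1\ge t>\mu$ on $\cP_\Gamma$, which is false. This proves the claim.

Now let $t\downarrow\mu$ and $r'\downarrow0$. The midpoints of the pairs given by the claim lie within distance $\eps$ of $\Gamma$, so the pairs stay bounded. A subsequence converges to a pair in $\cP_\Gamma$ with $m'=w$ and $h_1(z)=\mu$. Since $h_0\ge\mu$ on $\cP_\Gamma$, its displacement is $z_0$. We have thus found, for every $w\in\R^2$, a point $m(w)$ with
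\begin{equation}\label{eq:mw}
\pi(m(w))=w,\qquad \big(m(w)+\tfrac12z_0,\ m(w)-\tfrac12z_0\big)\in\cP_\Gamma,\qquad |m(w)-s(w)|\le\eps/10 .
\end{equation}
The last bound comes from Lemma~\ref{lem:mid}.

\medskip\noindent\textbf{Step 3: the points $m(w)$ form a plane.}
Let $|w-\tilde w|\le\eps/10$ and $U=m(w)-m(\tilde w)$. By \eqref{eq:mw} and Step 1 we have $|U_3|\le4\eps/10$, and so $|U|\le\eps/2$. The pair
\[
\big(m(w)+\tfrac12z_0,\ m(\tilde w)-\tfrac12z_0\big)\in Z_1\times Z_2
\]
has displacement $z_0+U$, so it belongs to $\cP$. Its midpoint is within $\eps/4$ of $m(w)$. Its point $\xi$ therefore lies in the cylinder of Lemma~\ref{lem:mid} about $m(w)$, and hence in $\Gamma$. The same holds with $w$ and $\tilde w$ exchanged. By the definition of $\mu$,
\[
h_0(z_0\pm U)\ge\mu=h_0(z_0).
\]
Let $n=Dh_0(z_0)$. Since $D^2h_0\le4\,\mathrm{Id}$, Taylor's formula gives $|\langle n,U\rangle|\le2|U|^2$. Together with $|n-e|\le4\eps$, this implies $|U_3|\le5\eps|U|$, and so $|U|\le2|w-\tilde w|$. We conclude that
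\[
|\langle n,m(w)\rangle-\langle n,m(\tilde w)\rangle|\le8|w-\tilde w|^2 .
\]
Hence $\langle n,m(w)\rangle$ is constant. As $\pi(m(w))=w$, the set $P=m(\R^2)$ is a full plane. By \eqref{eq:mw}, the planes $P_1=P+\frac12z_0$ and $P_2=P-\frac12z_0$ lie in $Z_1\setminus B_1$ and $Z_2\setminus B_2$ respectively. Their distance is at most $|z_0|<\delta'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surfaces}]
Let $Z_i$ and $B_i$ be the images of $\Sigma_i$ and $\de\Sigma_i$. By Lemma~\ref{lem:examples}, $Z_i$ is $a$-minimal off $B_i$. Suppose that $\delta<\delta_\de$, which is automatic when both boundaries are empty. Theorem~\ref{thm:sets} gives parallel planes $P_i\subset Z_i\setminus B_i$. By Lemma~\ref{lem:plane} we have $Z_i=P_i$, and so $B_i=\emptyset$.
\end{proof}

\section{Halfspace theorems}\label{sec:halfspace}

\subsection{Proof of Theorem \ref{thm:xavier}: non-proper surfaces}

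Here the surface itself serves as the Riemann domain.

\begin{proof}[Proof of Theorem \ref{thm:xavier}]
Let $\Sigma$ be the surface, with $|A|\le\kappa$ for some $\kappa>0$. We may assume that the height $x_3$ has infimum $0$ on $\Sigma$. If $x_3\equiv0$, then $\Sigma$ is a plane by completeness. So suppose that $\sup_\Sigma x_3>0$.

The second derivative of $x_3$ along unit speed geodesics is at most $\kappa$. Since $x_3\ge0$ and $\Sigma$ is complete, this gives $|\nabla_\Sigma x_3|^2\le2\kappa x_3$. Fix $t\in(0,1)$ with $8\kappa t\le1$ and $2t<\sup_\Sigma x_3$, and let $\Omega=\{x_3<2t\}\subset\Sigma$. Then $(\Omega,\pi)$ is a Riemann domain, and its sections are graphs with slope at most $1$. It has no entire section, since the image of such a section would be open and closed in $\Sigma$, and this would force $\Omega=\Sigma$.

We claim that through every $\xi$ with $x_3(\xi)\le t$ there is a section over the Euclidean disc of radius $t$ about $\pi(\xi)$. The proof of Lemma~\ref{lem:radius} applies equally to the Euclidean norm. If the maximal disc had radius $R<t$, the section over it would be Lipschitz as a map into $\Sigma$, with $x_3\le t+R<2t$. By completeness it would extend to the closed disc with values in $\Omega$, and then to a neighborhood of each boundary point. This contradicts Lemma~\ref{lem:radius}(1). In particular there is $r\in(0,1]$ such that $D(\cdot,e)\ge r$ on $\{x_3\le t\}$.

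On this set define
\[
\Phi=x_3+\eta\log\Big(1+\log\frac{D(\cdot,e)}r\Big).
\]
For small $\eta>0$ its infimum $I$ is less than $t$. For small $\theta>0$ choose $\xi_\theta$ with $\Phi(\xi_\theta)<I+\theta t^2/4<t$. Let $\Delta$ be the image of the closed disc of radius $t/2$ about $w_\theta=\pi(\xi_\theta)$ under the section through $\xi_\theta$. The function $\Phi+\theta|x'-w_\theta|^2$ attains its minimum on the compact set $\Delta\cap\{x_3\le t\}$. At a minimum point we have $|x'-w_\theta|<t/2$ and $x_3\le\Phi<t$.

By Lemma~\ref{lem:radius}(2), for a suitable $p$ in \eqref{eq:b}, the function
\[
\varphi(x)=x_3+b(x,e)+\theta|x'-w_\theta|^2
\]
has a local minimum on the $a$-minimal graph $\Delta$ at this interior point. As in \eqref{eq:bounded}, we have $R\ge r$ there, and $\ell$ and $R$ are bounded independently of $\theta$. By \eqref{eq:bder},
\[
|a(D\varphi)-a(e)|\le C\Big(\frac{\eta}{r\ell}+\theta\Big).
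\]
Hence \eqref{eq:visc} and \eqref{eq:bstrict} yield \eqref{eq:final}. Taking first $\eta/r$ small and then $\theta\to0$, we reach a contradiction.
\end{proof}

\subsection{Proof of Corollary \ref{cor:generic}: generic translations}

\begin{proof}[Proof of Corollary \ref{cor:generic}]
Suppose that $\dist(\Sigma_1,\Sigma_2)>0$. By Lemma~\ref{lem:examples} and Theorem~\ref{thm:sets}, the closures of the two surfaces contain parallel planes $P_1$ and $P_2$. If $\Sigma_1$ is proper, then it equals $P_1$ by Lemma~\ref{lem:plane}. If $\Sigma_1$ has bounded curvature, then it lies on one side of $P_2$, and it is a plane by Theorem~\ref{thm:xavier}. The same applies to $\Sigma_2$. So the two surfaces are disjoint planes, contrary to the hypothesis.

Applying this to $\Sigma_1$ and $\Sigma_2+v$ for every $v$, we see that the map
\[
\Sigma_1\times\Sigma_2\to\R^3,\qquad (x,y)\mapsto x-y,
\]
has dense image. This map is a submersion on the open set $W$ where $T_x\Sigma_1\ne T_y\Sigma_2$. If the tangent planes agreed on a non-empty open subset of $\Sigma_1\times\Sigma_2$, the two surfaces would contain parallel planar pieces. By Lemma~\ref{lem:plane} and completeness, they would then be parallel planes. Hence $W$ is dense. Its image is therefore open and dense in $\R^3$, and it consists of translations $v$ with the required property.
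\end{proof}

\subsection{Proof of Theorem \ref{thm:graph}: distance zero from a graph}

\begin{proof}[Proof of Theorem \ref{thm:graph}]
Assume that $\delta<\delta_\de$. It is enough to show that $Z_2$ contains a plane, because $Z_2$ is a graph. If $\delta>0$, this follows from Theorem~\ref{thm:sets}. So let $\delta=0$.

Extend $f$ to an $L$-Lipschitz function on $\R^2$, and set $g(x)=x_3-f(x')$. The function $g$ is $L_0$-Lipschitz, where $L_0=\sqrt{1+L^2}$. Fix $0<\tau_1<\delta_\de$. If $x\in Z_1$ satisfies $x'\in K$ and $|g(x)|\le\tau_1$, then
\begin{equation}\label{eq:interior}
x\notin B_1,\qquad x'\notin\de K,\qquad g(x)\ne0 .
\end{equation}
The first two properties follow from $\tau_1<\delta_\de$, and the third from disjointness.

Take $x_k\in Z_1$ with $\dist(x_k,Z_2)\to0$. Then $g(x_k)\to0$. Also $x_k'\in K$ for large $k$, since otherwise $\dist(x_k,B_2)\to0$ along a subsequence. After passing to a subsequence, and reflecting the third coordinate if necessary, we may assume that $g(x_k)>0$. For small $\tau>0$ define
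\begin{gather*}
\tilde Z_1=\{x\in Z_1:\ x'\in K,\ 0\le g(x)\le\tau_1\},\qquad \tilde B_1=\tilde Z_1\cap\{g=\tau_1\},\\
\tilde Z_2=Z_2-\tau e,\qquad \tilde B_2=B_2-\tau e .
\end{gather*}
These sets are closed. By \eqref{eq:interior}, the set $\tilde Z_1\setminus\tilde B_1$ is relatively open in $Z_1\setminus B_1$. So each $\tilde Z_i$ is $a$-minimal off $\tilde B_i$. Since $g=-\tau$ on $\tilde Z_2$, we have
\[
\frac\tau{L_0}\le\dist(\tilde Z_1,\tilde Z_2)\le\tau,\qquad \dist(\tilde B_1,\tilde Z_2)\ge\frac{\tau_1}{L_0},\qquad \dist(\tilde Z_1,\tilde B_2)\ge\delta_\de-\tau .
\]
For small $\tau$, Theorem~\ref{thm:sets} applies and shows that $\tilde Z_2$ contains a plane.
\end{proof}

\appendix

\section{Auxiliary lemmas}\label{sec:aux}

The first lemma lists the examples of $a$-minimal sets used above. Part (3) is the barrier principle for varifolds, which goes back to \cite{SW}; see also \cite{DDH}. We include the short proof.

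\begin{lemma}\label{lem:examples}
In each of the following cases, $Z$ is $a$-minimal off $B$.
\begin{enumerate}
\item $Z$ is the image of a properly immersed $a$-minimal surface, and $B$ is the image of its boundary.
\item $Z$ is the closure of the image of a complete $a$-minimal surface without boundary and with bounded second fundamental form, and $B=\emptyset$.
\item $a=|p|D^2F$ for an even elliptic integrand $F$, the set $B$ is closed, $V$ is an $F$-stationary $2$-varifold in $\R^3\setminus B$, and $Z=\spt\|V\|\cup B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varphi$ and $x$ be as in Definition~\ref{def:set}. Adding $|\cdot-x|^4$ to $\varphi$, we may assume that the local minimum is strict.

(1) At a preimage of $x$, the vector $D\varphi$ is normal to the surface, and the Hessian of the restriction of $\varphi$ is non-negative. This Hessian is $D^2\varphi+\langle D\varphi,\nu\rangle A$ on the tangent plane, up to the sign convention for $A$. Contracting with $a(\nu)$ gives \eqref{eq:visc}.

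(2) Take points $x_k$ of the surface converging to $x$. The surface contains graphical discs of a fixed small radius centered at $x_k$. For large $k$, the minimum of $\varphi$ on such a disc is attained at an interior point, and these points converge to $x$. Apply the computation in (1) and pass to the limit.

(3) The first variation is
\[
\delta_FV(X)=\int\big[F(\nu)\dive X-\langle\nu,DX\,DF(\nu)\rangle\big]\,dV .
\]
Suppose that \eqref{eq:visc} fails, and normalize $\varphi(x)=0$. The field $Y=DF(D\varphi)$ satisfies $\dive Y\le-c<0$ near $x$. It also satisfies $(DY)^TD\varphi=0$, because $D^2F(p)p=0$. Let $\chi(s)=(\tau-s)_+^2$ with $\tau>0$ small. Since the minimum is strict, there is a $C^1$ field $X$, supported in a small ball about $x$, which equals $\chi(\varphi)Y$ near the part of $Z$ in that ball. For this field the integrand is
\[
\chi\big[F(\nu)\dive Y-\langle\nu,DY\,DF(\nu)\rangle\big]+\chi'\big[F(\nu)F(D\varphi)-\langle\nu,Y\rangle\langle D\varphi,DF(\nu)\rangle\big].
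\]
Let $d$ be the distance from $\nu$ to $\{\pm D\varphi/|D\varphi|\}$. The first bracket is at most $-c+Cd$. By ellipticity and evenness, $|\langle\nu,Y\rangle|\le F(\nu)-cd^2$ and $|\langle D\varphi,DF(\nu)\rangle|\le F(D\varphi)$. So the second bracket is at least $cd^2$. On $Z$ we have $\varphi\ge0$, and hence $\chi'\le-2\chi/\tau$. The integrand is therefore at most $\chi\,(-c+Cd-cd^2/\tau)$, which is at most $-c\chi/2$ for small $\tau$. Thus $\delta_FV(X)<0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:plane}
Let $\Sigma$ be a connected immersed $a$-minimal surface, possibly with boundary, and let $P$ be a plane. If a non-empty open subset of $\Sigma$ is mapped into $P$, then all of $\Sigma$ is mapped into $P$. In particular, if the image of $\Sigma$ contains $P$, then it equals $P$.
\end{lemma}

\begin{proof}
Locally, a graph $f$ over $P$ solves $\tr(a'(-Df,1)D^2f)=0$. This is a linear elliptic equation for $f$ with $C^1$ coefficients. By unique continuation \cite{HW}, the set of interior points of $\Sigma$ having a neighborhood mapped into $P$ is closed in the interior of $\Sigma$. It is also open, and the first assertion follows by connectedness.

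For the second assertion, cover $\Sigma$ by countably many compact embedded discs or half-discs. By Baire's theorem, the image of one of them contains an open subset of $P$. By invariance of domain, an open subset of $\Sigma$ is then mapped into $P$.
\end{proof}

\end{document}
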